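\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\EE}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\cA}{\mathcal A}
\newcommand{\cC}{\mathcal C}
\newcommand{\cG}{\mathcal G}
\newcommand{\Var}{\operatorname{Var}}

\title{The stiffness exponent of the planar spin glass\\ is smaller than $1/2$ at every temperature}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We consider the Edwards--Anderson Ising spin glass on the two-dimensional torus of side $L$. We prove that the free energy difference between periodic and antiperiodic boundary conditions has variance $O(L^{1-c})$, with one constant $c>0$ for all temperatures. Thus the Fisher--Huse bound $\theta\le(d-1)/2$ on the stiffness exponent is never attained in $d=2$. The couplings may have any even log-concave density, in particular the Gaussian one.

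The same estimate holds for the free energy of a pair of defects as a function of their distance. The proof shows that linear growth of the variance would produce a scaling limit with incompatible properties.
\end{abstract}

\section{Introduction and statement of main results}

(a) The rigidity of a spin system can be tested by twisting its boundary condition. In a ferromagnet at low temperature the twist forces a domain wall, whose free energy is of order $L^{d-1}$. In the spin glass of Edwards and Anderson \cite{EA} this free energy has a random sign, and its typical size is written as $L^\theta$. The \emph{stiffness exponent} $\theta$ is the basic parameter of the scaling theory of spin glasses \cite{McM,BM,FH}.

Fisher and Huse \cite{FH} argued that $\theta\le(d-1)/2$, and this inequality has long been a theorem. Equality would mean that the wall fluctuates as strongly as a sum of $L^{d-1}$ independent terms. We show that in the plane the inequality is strict, by a margin which does not depend on the temperature.

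\medskip
(b) Let $L\ge3$ and let $E$ be the edge set of the torus $(\Z/L\Z)^2$. We place the spins on the $L^2$ unit squares, which again form a torus of side $L$. For a configuration $\sigma$ of $\pm1$ spins and an edge $e$, let $\sigma_e$ be the product of the two spins adjacent to $e$. The partition function at inverse temperature $\beta\in(0,\infty)$ is
\[
Z(J)=\sum_\sigma\exp\Bigl(\beta\sum_{e\in E}J_e\sigma_e\Bigr).
\]
Throughout the paper, the couplings $J_e$ are independent, with a common \emph{even log-concave density of variance one}. Gaussian, uniform and two-sided exponential couplings are examples.

Put $Z^{\rm per}=Z(J)$. Let $Z^{\rm ap}$ be the partition function obtained by reversing the signs of the $L$ couplings on one horizontal circle of the torus.

\begin{theorem}\label{main}
There are universal constants $c>0$ and $C<\infty$ such that, for all $L\ge3$ and all $\beta>0$,
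\[
\Var\bigl(\log Z^{\rm ap}-\log Z^{\rm per}\bigr)\le C(1+\beta^2)L^{1-c}.
\]
In particular,
\[
\theta(\beta):=\limsup_{L\to\infty}\frac{\log\Var(\log Z^{\rm ap}-\log Z^{\rm per})}{2\log L}\le\frac{1-c}2 .
\]
\end{theorem}

(c) The wall need not be closed. Given $x\in\Z^2\setminus\{0\}$, take a lattice path from $0$ to $x$, project it to the torus, and reverse a coupling each time the projected path traverses its edge. Let $D(x)$ be the resulting change of $\log Z$. It does not depend on the path. It is the logarithm of the disorder correlation of Kadanoff and Ceva \cite{KC}, and it measures the cost of a pair of defects at $0$ and $x$. The choice $x=(L,0)$ gives the antiperiodic twist. Hence Theorem~\ref{main} is contained in the following statement.

\begin{theorem}\label{seam}
There are universal constants $c\in(0,1)$ and $C<\infty$ such that, for all $L\ge3$, $\beta>0$ and $x\in\Z^2\setminus\{0\}$,
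\[
\EE D(x)^2\le C(1+\beta^2)|x|^{1-c}.
\]
\end{theorem}

(d) The estimate passes to zero temperature. It also controls the tails of $D(x)$ and its weight near zero.

\begin{corollary}\label{cor}
With the same $c$ and a universal constant $C$, the following hold.

\textup{(i)} The periodic and antiperiodic ground state energies differ by a random variable of variance at most $CL^{1-c}$.

\textup{(ii)} For all $t>0$,
\[
\PP\bigl(|D(x)|\ge t(1+\beta)|x|^{(1-c)/2}\bigr)\le2e^{-t/C}.
\]

\textup{(iii)} The two boundary conditions compete at least at the rate
\[
\EE\Bigl[\frac{Z^{\rm per}Z^{\rm ap}}{(Z^{\rm per}+Z^{\rm ap})^2}\Bigr]\ge\frac{L^{-(1-c)/2}}{C(1+\beta)}.
\]
\end{corollary}

(e) The variance bound of order $L^{d-1}$ goes back to unpublished work of Aizenman and Fisher and of Newman and Stein. Stein \cite{Stein} presents a proof and discusses the open problem of finding the true size of interface free energies. For bounds of the same order see \cite{CGG} and, recently, \cite{CWZ}. Lower bounds of volume order for a different quantity, the free energy difference between hypothetical incongruent states, are proved in \cite{ANSW}. We know of no earlier bound with a smaller power of $L$ at low positive temperatures.

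Two of our tools have a history. The first is the combination of gauge symmetry with Pr\'ekopa's theorem \cite{Pre}. Aronow and Lopatto \cite{AL} use it to obtain log-concavity for the Sherrington--Kirkpatrick free energy; see also \cite{BoM}. Proposition~\ref{prekopa} applies their device to ratios of twisted partition functions. The second is path switching. Planar spin glasses are matching problems \cite{BMRU}, and switching along a path in the superposition of two matchings is a standard method \cite{ALW,McQ}. The four-point condition (W3) below, to which it leads, is a case of the exchange axiom for valuated $\Delta$-matroids \cite{DW}.

\medskip
(f) Much more than Theorem~\ref{main} is expected. Simulations with Gaussian couplings give $\theta\approx-0.28$ at zero temperature \cite{HY}, and the planar model is believed to have no spin glass order at any positive temperature. We prove neither statement. Our constant $c$ comes from a compactness argument and is not explicit, and our hypothesis excludes $\pm1$ couplings.

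The new steps in the proof are these:
\begin{itemize}
\item We show that almost linear growth of the variance over many scales yields a limiting field of defect energies. On an event of probability at least $1/4$, this field satisfies an exact four-point condition, although the temperature is positive.
\item We deduce from log-concavity a law of large numbers for the squared increments of this field along lines. No decay of correlations is needed.
\item We show that the four-point condition and the law of large numbers together contradict the symmetry of the square lattice.
\end{itemize}

\subsection{Outline}

Section~\ref{setup} introduces twists and defects and records the subadditivity of the variance. It also states the switching inequality, Theorem~\ref{switch}. That inequality holds for each realization of the couplings, and its combinatorial proof is given separately in Section~\ref{proofswitch}.

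Section~\ref{logconc} contains the log-concavity statement, together with tail and small ball estimates.

In Section~\ref{rigid} we list four properties which a scaling limit with linear variance would have, and prove that no random field has all of them. The main step compares the diagonals of a large square with its sides. This section does not refer to the spin system.

In Section~\ref{estimates} we construct the limit under the assumption that subadditivity is almost sharp over more and more scales. The contradiction gives a fixed gain over a fixed number of scales. Iterating this gain proves the main results.

\section{Set-up and basic concepts}\label{setup}

The symmetric difference of sets is denoted by $+$. The coordinate vectors of $\Z^2$ are $e_1$ and $e_2$.

\subsection{Twists}

For $B\subset E$, let $Z_B$ be the partition function with the signs of the couplings in $B$ reversed. The sets $\{e:\sigma_e=-1\}$ form a subgroup $\cC$ of $(2^E,+)$, generated by the boundaries of the unit squares. Each element of $\cC$ comes from exactly two spin configurations. Therefore
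\begin{equation}\label{contour}
Z_B=2\exp\Bigl(\beta\sum_{e\in E}J_e\Bigr)\sum_{\omega\in B+\cC}\ \prod_{e\in\omega}e^{-2\beta J_e}.
\end{equation}
In particular, $Z_B$ depends only on the class $g$ of $B$ in the group $\cG=2^E/\cC$. We call $g$ a \emph{twist} and write
\[
Z_g=Z_B,\qquad\Phi(g)=\log Z_g .
\]
The set $\partial g$ of vertices of odd degree in $B$ also depends only on $g$. The subgroup
\[
H=\{g\in\cG:\partial g=\varnothing\}
\]
is the first homology group of the torus modulo $2$. It has four elements, corresponding to the four choices of periodic or antiperiodic boundary conditions.

\subsection{Defects}

Let $\cA$ be the group of finite subsets of $\Z^2$ of even cardinality. Given $A\in\cA$, choose a finite set of edges of $\Z^2$ whose vertices of odd degree are the points of $A$. Project it to the torus, counting edges modulo $2$, and let $[A]\in\cG$ be the class of the projection.

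Two choices differ by a sum of boundaries of unit squares. Hence $A\mapsto[A]$ is a well-defined homomorphism, and
\[
D(x)=\Phi([\{0,x\}])-\Phi(0).
\]

\subsection{The variance of a twist}

Put
\[
Q(g)=\EE\bigl(\Phi(g)-\Phi(0)\bigr)^2,\qquad Q(x)=Q([\{0,x\}])=\EE D(x)^2 .
\]

\begin{lemma}\label{basic}
\textup{(i)} For each $g\in\cG$, the random functions $\Phi(g+\cdot)$ and $\Phi$ have the same law. In particular, $\Phi(g)-\Phi(0)$ is symmetric.

\textup{(ii)} The law of $(\Phi([A]))_{A\in\cA}$ is invariant under translations of $\Z^2$ and under rotation by $\pi/2$.

\textup{(iii)} $Q(g+g')\le Q(g)+Q(g')$ for all $g,g'\in\cG$.

\textup{(iv)} $Q(x)\le4\beta^2|x|_1$.
\end{lemma}

\begin{proof}
The law of $J$ is invariant under sign changes and under the symmetries of the torus. This gives (i) and (ii).

Real numbers $y_1,\dots,y_4$ and signs $s_1,\dots,s_4$ with sum zero satisfy
\[
\Bigl(\sum_is_iy_i\Bigr)^2=-\sum_{i<j}s_is_j(y_i-y_j)^2 .
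\]
Together with (i), this yields
\[
\EE\bigl(\Phi(0)-\Phi(g)-\Phi(g')+\Phi(g+g')\bigr)^2=2\bigl(Q(g)+Q(g')-Q(g+g')\bigr),
\]
and (iii) follows. Reversing $J_e$ changes $\log Z$ by at most $2\beta|J_e|$, so (iii) implies (iv).
\end{proof}

Part (iv) is the Fisher--Huse bound in the plane.

\subsection{The switching inequality}

The following result is the place where we use that domain walls in two dimensions are curves. It is proved in Section~\ref{proofswitch}.

\begin{theorem}\label{switch}
Let $A=\{x_1,x_2,x_3,x_4\}$ consist of four distinct points of $\Z^2$, and put $g_j=[\{x_1,x_j\}]$ for $j=2,3,4$. Then, for every $J$ and every $g\in\cG$,
\[
Z_g\,Z_{g+[A]}\le\sum_{j=2}^4\sum_{h\in H}Z_{g+g_j+h}\,Z_{g+[A]+g_j+h}.
\]
\end{theorem}

\section{Log-concavity}\label{logconc}

We use Pr\'ekopa's theorem \cite[Theorem 6]{Pre}: if $F:\R^k\times\R^n\to[0,\infty)$ is log-concave, then so is $t\mapsto\int F(y,t)\,dy$.

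\begin{proposition}\label{prekopa}
For any $g_1,\dots,g_n\in\cG$, the function
\[
\Psi(t)=\EE\Bigl[\frac{Z_0}{Z_0+\sum_ie^{t_i}Z_{g_i}}\Bigr],\qquad t\in\R^n,
\]
is log-concave.
\end{proposition}

\begin{proof}
Expand the numerator as a sum over $\sigma$. In the term indexed by $\sigma$, substitute $J_e\sigma_e$ for $J_e$. This changes neither the law of $J$ nor any $Z_g$. Hence all terms are equal. With $p$ denoting the density of the couplings,
\[
\Psi(t)=2^{L^2}\int\exp\Bigl(\beta\sum_eJ_e-\log\Bigl(Z_0+\sum_ie^{t_i}Z_{g_i}\Bigr)\Bigr)\prod_ep(J_e)\,dJ .
\]
The argument of the logarithm is a sum of exponentials of linear functions of $(J,t)$. The logarithm is therefore convex in $(J,t)$, and Pr\'ekopa's theorem applies.
\end{proof}

\begin{corollary}\label{scale}
Let $g\in\cG$, $D=\Phi(g)-\Phi(0)$ and $s=(Q(g)+\pi^2/3)^{1/2}$. Then:

\textup{(i)} $\PP(|D|\ge t)\le2e^{-t/(4s)}$ for $t\ge0$;

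\textup{(ii)} $\PP(|D|\le t)\le2(e^{3t/s}-1)$ for $t\ge2$;

\textup{(iii)} $\EE[e^D/(1+e^D)^2]\ge1/(8s)$.
\end{corollary}

\begin{proof}
Let $\Lambda$ be independent of $D$, with $\PP(\Lambda\le u)=1/(1+e^{-u})$. Then $Y=D+\Lambda$ is symmetric and $\EE Y^2=s^2$. By Proposition~\ref{prekopa},
\[
\Psi(t)=\EE\frac1{1+e^{t+D}}=\PP(Y\le-t)=\PP(Y\ge t)
\]
is log-concave. We have $\Psi(0)=1/2$. Put $\rho=-2\Psi'(0)=2\EE[e^D/(1+e^D)^2]$. The tangent to $\log\Psi$ at zero gives
\begin{equation}\label{tangent}
\Psi(t)\le\tfrac12e^{-\rho t}\qquad\text{for all }t\in\R .
\end{equation}
Thus $s^2=4\int_0^\infty t\Psi(t)\,dt\le2/\rho^2$. On the other hand, Chebyshev's inequality gives $\Psi(-2s)\ge7/8$, so $e^{2\rho s}\ge7/4$ by \eqref{tangent}. Altogether,
\[
\frac1{4s}\le\rho\le\frac{\sqrt2}s .
\]
This proves (iii). Part (i) follows from $\PP(D\ge t)\le2\Psi(t)$ and symmetry. Finally, $\PP(|\Lambda|\le t)\ge1/2$ for $t\ge2$. Hence
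\[
\tfrac12\PP(|D|\le t)\le\PP(|Y|\le2t)=2\Psi(-2t)-1\le e^{2\rho t}-1,
\]
which gives (ii).
\end{proof}

\section{Nonexistence of linear defect fields}\label{rigid}

\subsection{Linear defect fields}

We call the eight vectors $\pm e_1$, $\pm e_2$, $\pm e_1\pm e_2$ \emph{steps}. For a function $W:\cA\to\R$ and $B\in\cA$ put
\[
W_B(A)=W(B+A)-W(B).
\]

\begin{definition}\label{field}
A \emph{linear defect field} is a pair $(W,I)$. Here $W=(W(A))_{A\in\cA}$ is a family of real random variables with finite fourth moments and $W(\varnothing)=0$, and $I$ is a $\{0,1\}$-valued random variable with $\EE I>0$. The following properties are required.
\begin{itemize}
\item[(W1)] For each $B\in\cA$, the pair $(W_B,I)$ has the same law as $(W,I)$. The law of $W$ is invariant under translations of $\Z^2$.

\item[(W2)] There are $N_1,N_2\ge0$ with $N_1+N_2=1$ such that
\[
\EE W(\{0,nx\})^2=nN(x)
\]
for all $n\ge1$ and all steps $x$. Here $N(x)=N_1$ for the four axis steps and $N(x)=N_2$ for the four diagonal steps.

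\item[(W3)] For each set $A=\{x_1,x_2,x_3,x_4\}$ of four points, almost surely on $\{I=1\}$, the maximum of the four numbers
\[
W(B)+W(A+B),\qquad B\in\{\varnothing,\{x_1,x_2\},\{x_1,x_3\},\{x_1,x_4\}\},
\]
is attained at least twice.

\item[(W4)] Let $A_1,\dots,A_n\in\cA$ and $s>0$. Let $\gamma_1,\dots,\gamma_n$ be independent standard Gaussian variables, independent of $W$. Then
\[
u\mapsto\PP\Bigl(W\Bigl(\sum_{i\in U}A_i\Bigr)+s\sum_{i\in U}(\gamma_i+u)<0\text{ for all nonempty }U\subset\{1,\dots,n\}\Bigr)
\]
is log-concave on $\R$.
\end{itemize}
\end{definition}

\begin{theorem}\label{none}
There is no linear defect field.
\end{theorem}

\begin{remark}
Property (W4) cannot be dropped. Choose $v\in\{e_1,e_2\}$ by a fair coin, and let $(\eta_k)_{k\in\Z}$ be independent centered Gaussian variables of variance $2/3$, independent of $v$. Let $W(A)$ be the sum of those $\eta_k$ for which $\{y\in A:y\cdot v\le k\}$ has odd cardinality. With $I=1$, this field satisfies (W1)--(W3). Each of its samples is one-dimensional, and only their mixture has the symmetry of the lattice. Log-concavity is what excludes such mixtures.
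\end{remark}

For the rest of this section we assume that $(W,I)$ is a linear defect field.

\subsection{Expansion in cuts}

Let $P\subset\Z^2$ be finite and nonempty, and let $\cA_P$ be the group of its even subsets. A \emph{cut} of $P$ is a subset $S\subset P$, identified with its complement. The characters of $\cA_P$ are the functions $\chi_S(A)=(-1)^{|S\cap A|}$, one for each cut. Thus there are random coefficients $w_S$, depending on $P$, with
\[
W(A)=\sum_Sw_S\chi_S(A),\qquad A\in\cA_P .
\]
We call a cut \emph{active} if it is nontrivial and $w_S\ne0$. For distinct $y,z\in P$ we have
\[
W_B(\{y,z\})=-2\sum_{S\text{ separates }y,z}w_S\chi_S(B).
\]
By Parseval's identity,
\begin{equation}\label{nu}
\nu_P(y,z):=4\sum_{S\text{ separates }y,z}w_S^2=\frac1{|\cA_P|}\sum_{B\in\cA_P}W_B(\{y,z\})^2 .
\end{equation}
The random variable $\nu_P(y,z)$ depends on $P$. By (W1), the following two expectations do not:
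\begin{equation}\label{meannu}
\EE\nu_P(y,z)=\EE W(\{y,z\})^2,\qquad\EE[\nu_P(y,z)I]=\EE[W(\{y,z\})^2I].
\end{equation}

A \emph{segment} with step $x$ is a sequence $y_i=y_0+ix$, $0\le i\le n$. The pairs $\{y_{i-1},y_i\}$ are its \emph{links}.

\begin{lemma}\label{once}
If $P$ contains a segment, then almost surely each active cut of $P$ separates at most one of its links.
\end{lemma}

\begin{proof}
Let $k_S$ be the number of links separated by $S$. Then
\[
\sum_{i=1}^n\nu_P(y_{i-1},y_i)-\nu_P(y_0,y_n)=4\sum_S\bigl(k_S-1_{\{k_S\text{ odd}\}}\bigr)w_S^2 .
\]
The left-hand side has mean zero by \eqref{meannu}, (W1) and (W2). On the right, the coefficient of $w_S^2$ is nonnegative, and it is positive if $k_S\ge2$.
\end{proof}

\subsection{A law of large numbers along segments}

\begin{lemma}\label{lln}
There is a constant $C_W$ such that, for every segment $y_0,\dots,y_n$ with step $x$ and every finite set $P$ containing it,
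\[
\EE\bigl|\nu_P(y_0,y_n)-nN(x)\bigr|\le C_Wn^{3/4}.
\]
\end{lemma}

\begin{proof}
Put $A_i=\{y_{i-1},y_i\}$ and $K_i=W(A_i)$. By Lemma~\ref{once}, the character of an active cut equals $-1$ on at most one $A_i$. Hence, almost surely,
\[
W\Bigl(\sum_{i\in U}A_i\Bigr)=\sum_{i\in U}K_i\qquad\text{for all }U\subset\{1,\dots,n\}.
\]
Replacing $W$ by $W_{A_j}$ therefore reverses the sign of $K_j$ and leaves the other $K_i$ unchanged. By (W1), the law of $(K_1,\dots,K_n)$ is invariant under all sign changes.

Let $\mathcal N$ be the standard Gaussian distribution function. The function in (W4) is now
\[
f(u)=\EE\prod_{i=1}^n\mathcal N(-u-K_i/s)=2^{-n}\,\EE\prod_{i=1}^n\varphi_i(u),
\]
where $\varphi_i(u)=\mathcal N(-u-K_i/s)+\mathcal N(-u+K_i/s)$. With $\xi_i=\exp(-K_i^2/(2s^2))$ we have
\[
\varphi_i(0)=1,\qquad\varphi_i'(0)=-\sqrt{2/\pi}\,\xi_i,\qquad\varphi_i''(0)=0 .
\]
The derivatives of $\varphi_i$ are bounded, so we may differentiate under the expectation. Log-concavity gives $f(0)f''(0)\le f'(0)^2$, that is,
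\[
\EE\sum_{i\ne j}\xi_i\xi_j\le\Bigl(\EE\sum_i\xi_i\Bigr)^2 .
\]
Consequently $\Var(\sum_i\xi_i)\le\EE\sum_i\xi_i^2\le n$. Since
\[
0\le K_i^2-2s^2(1-\xi_i)\le\frac{K_i^4}{4s^2}
\]
and the $K_i$ are identically distributed, it follows that
\[
\EE\Bigl|\sum_iK_i^2-nN(x)\Bigr|\le2s^2\sqrt n+\frac{n\,\EE K_1^4}{2s^2}.
\]
For $s^2=n^{1/4}$ the right-hand side is at most $C_Wn^{3/4}$.

Finally, Lemma~\ref{once} and \eqref{nu} give
\[
\nu_P(y_0,y_n)=\sum_i\nu_P(y_{i-1},y_i)=\frac1{|\cA_P|}\sum_{B\in\cA_P}\sum_iW_B(A_i)^2 .
\]
This is an average of random variables, each distributed as $\sum_iK_i^2$. The claim follows.
\end{proof}

\subsection{Sides and diagonals of a square}

Fix $x\in\{e_1,e_1+e_2\}$, and let $x^\perp$ be its rotation by $\pi/2$. For $n\ge1$ consider the square with corners
\[
c_1=0,\qquad c_2=nx,\qquad c_3=nx+nx^\perp,\qquad c_4=nx^\perp .
\]
We refer to the sides $c_1c_2$, $c_2c_3$, $c_3c_4$ and $c_4c_1$ as bottom, right, top and left. Each is a segment with $n$ links. Let $P$ be the union of these four segments. A cut is \emph{crossed} if it separates $\{c_1,c_3\}$ from $\{c_2,c_4\}$.

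\begin{lemma}\label{crossed}
Almost surely, no active cut of $P$ is crossed.
\end{lemma}

\begin{proof}
Let $C=\{c_1,c_2,c_3,c_4\}$. For any finite $P'\supset C$, the coefficients belonging to $P'$ satisfy
\[
\sum_{S\text{ crossed}}w_S\chi_S(B)=\frac18\sum_{A\in\cA_C}(-1)^{|A\cap\{c_1,c_3\}|}W_B(A),\qquad B\in\cA_{P'} .
\]
By Parseval's identity and (W1), the number
\[
\zeta=\EE\sum_{S\text{ crossed}}w_S^2
\]
does not depend on $P'$. It is also unchanged when the square is translated.

Take $P'=\{ix,\ ix+nx^\perp:0\le i\le Mn\}$, the union of two parallel segments. It contains the translates $C+knx$ for $0\le k<M$. Suppose that an active cut of $P'$ is crossed for the $k$th translate. Then it separates a link of each of the two segments within that translate. By Lemma~\ref{once} it separates no other link of either segment. Hence it is crossed for no other translate, and it separates $0$ from $nx^\perp$. Summing over cuts gives
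\[
4M\zeta\le\EE\nu_{P'}(0,nx^\perp)=nN(x).
\]
Since $M$ is arbitrary, $\zeta=0$.
\end{proof}

\begin{lemma}\label{dichotomy}
Almost surely on $\{I=1\}$, the sum $\nu_P(c_1,c_3)+\nu_P(c_2,c_4)$ equals
\[
\nu_P(c_1,c_4)+\nu_P(c_2,c_3)\qquad\text{or}\qquad\nu_P(c_1,c_2)+\nu_P(c_3,c_4).
\]
\end{lemma}

\begin{proof}
The $4n$ links of the sides form a cycle, and every cut separates an even number of them. By Lemmas~\ref{once} and~\ref{crossed}, an active cut separates exactly two links, lying on different sides. There are thus three types of active cuts: bottom--top, left--right, and corner cuts, which use two adjacent sides. For $B\in\cA_P$ put
\[
X(B)=\sum_{S\text{ bottom--top}}w_S\chi_S(B),\qquad Y(B)=\sum_{S\text{ left--right}}w_S\chi_S(B).
\]

Consider the four numbers $W(B+A)+W(B+C+A)$, where $C$ is the set of corners and $A$ runs through $\varnothing$, $\{c_1,c_2\}$, $\{c_1,c_3\}$, $\{c_1,c_4\}$. A corner cut has $\chi_S(C)=-1$ and contributes nothing. The four numbers are therefore
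\[
2\bigl(w_\varnothing\pm X(B)\pm Y(B)\bigr),
\]
with all four choices of signs. By (W1), property (W3) holds for $W_B$ as well. So on $\{I=1\}$ their maximum is attained twice, which means
\begin{equation}\label{XY}
X(B)Y(B)=0\qquad\text{for all }B\in\cA_P .
\end{equation}

For a set $U$ of links let $B_U\in\cA_P$ be their sum. Every element of $\cA_P$ has this form. The value $X(B_U)$ depends only on the bottom and top links in $U$, and $Y(B_U)$ only on the left and right links. These two parts of $U$ can be chosen separately. Hence \eqref{XY} forces $X$ or $Y$ to vanish identically.

If $X$ vanishes identically, no bottom--top cut is active. A corner cut separates the endpoints of exactly one diagonal, and those of exactly one of the left and right sides. A left--right cut separates the endpoints of both diagonals and of both these sides. By \eqref{nu} we obtain the first alternative. If $Y$ vanishes identically, we obtain the second in the same way.
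\end{proof}

\begin{proof}[Proof of Theorem~\ref{none}]
We have $N(x^\perp)=N(x)$. By Lemma~\ref{dichotomy}, on $\{I=1\}$,
\[
\bigl|\nu_P(c_1,c_3)+\nu_P(c_2,c_4)-2nN(x)\bigr|\le\sum_{i=1}^4\bigl|\nu_P(c_i,c_{i+1})-nN(x)\bigr|,
\]
where $c_5=c_1$. Lemma~\ref{lln} and \eqref{meannu} now give
\begin{equation}\label{sides}
\EE\bigl[\bigl(W(\{c_1,c_3\})^2+W(\{c_2,c_4\})^2\bigr)I\bigr]=2nN(x)\,\EE I+O(n^{3/4}).
\end{equation}
The diagonals are segments too. We can therefore evaluate the left-hand side a second time, applying \eqref{meannu} and Lemma~\ref{lln} to sets which contain them.

For $x=e_1$, each diagonal consists of $n$ diagonal steps. The left-hand side of \eqref{sides} is then $2nN_2\,\EE I+O(n^{3/4})$. Since $\EE I>0$, we get $N_2=N_1$.

For $x=e_1+e_2$, each diagonal consists of $2n$ axis steps. The left-hand side is then $4nN_1\,\EE I+O(n^{3/4})$, and we get $2N_1=N_2$.

Thus $N_1=N_2=0$, contrary to (W2).
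\end{proof}

\section{Estimates for the variance}\label{estimates}

We return to the spin glass. For $k\ge0$ put
\[
a_k=Q(2^ke_1)+Q(2^k(e_1+e_2)).
\]
Lemma~\ref{basic} gives $a_0\le12\beta^2$ and $a_{k+1}\le2a_k$.

\subsection{A gain over finitely many scales}

\begin{proposition}\label{gain}
There is an integer $m\ge2$ such that, for all $L$, $\beta$ and $k$ and every admissible coupling density,
\[
a_k\ge m\quad\Longrightarrow\quad a_{k+7m}\le\Bigl(1-\frac1m\Bigr)2^{7m}a_k .
\]
\end{proposition}

\begin{proof}
Suppose not. For each $m\ge2$ choose $L$, $\beta$, $k$ and a density for which the implication fails. We suppress their dependence on $m$, and all limits below are taken as $m\to\infty$ along a subsequence. We shall construct a linear defect field.

\medskip
(i) \emph{Choice of a scale.} Since $2^{-i}a_{k+i}$ is nonincreasing in $i$,
\begin{equation}\label{almost}
(1-1/m)2^ia_k\le a_{k+i}\le2^ia_k,\qquad0\le i\le7m .
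\end{equation}
The four open intervals $(2^{1-m}a_\ell,2^{m-1}a_\ell)$ with $\ell\in\{k,k+2m,k+4m,k+6m\}$ are therefore disjoint. One of them contains none of the three numbers $Q(h)$, $h\in H\setminus\{0\}$. Fix the corresponding $\ell$, and put $r=2^\ell$ and $a=a_\ell$. By \eqref{almost},
\begin{equation}\label{good}
a\ge m,\qquad a_{\ell+m}\ge(1-1/m)2^ma .
\end{equation}

Let $H_1$ be the set of $h\in H$ with $Q(h)\ge2^{m-1}a$. Passing to a subsequence, we may assume that $H_1$, viewed as a subset of $(\Z/2\Z)^2$, does not depend on $m$. All other $h\in H$ satisfy $Q(h)\le2^{1-m}a$. Put
\[
G_m(g,h)=a^{-1/2}\bigl(\Phi(g+h)-\Phi(g)\bigr).
\]
The law of this variable does not depend on $g$. Hence, for any deterministic choice of $g$ for each $m$, we have in probability
\begin{equation}\label{gaps}
G_m(g,h)\to0\quad\text{if }h\in H\setminus H_1,\qquad|G_m(g,h)|\to\infty\quad\text{if }h\in H_1 .
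\end{equation}
The first statement follows from Chebyshev's inequality. The second follows from Corollary~\ref{scale}(ii), with $t$ any fixed multiple of $\sqrt a$.

\medskip
(ii) \emph{The limit.} Define
\[
W^m(A)=a^{-1/2}\bigl(\Phi([rA])-\Phi(0)\bigr),\qquad I_m(g)=1_{\{G_m(g,h)<0\text{ for all }h\in H_1\}} .
\]
Each $A\in\cA$ is a sum of finitely many nearest neighbor pairs, and $Q(re_1)\le a$. By Lemma~\ref{basic}, $\EE W^m(A)^2$ is bounded in $m$. By Corollary~\ref{scale}(i), $W^m(A)$ has exponential tails uniformly in $m$. Since $\cA$ is countable, we may assume that $(W^m,I_m(0))$ converges in law to a pair $(W,I)$. All moments converge as well.

By Lemma~\ref{basic}(i), the event $\Phi(0)=\max_{h\in H}\Phi(h)$ has probability at least $1/4$. By \eqref{gaps}, the probability that $\Phi(0)=\Phi(h)$ for some $h\in H_1$ tends to zero. Thus $\EE I\ge1/4$.

\medskip
(iii) \emph{Property \textup{(W1)}.} Translation invariance follows from Lemma~\ref{basic}(ii). Fix $B\in\cA$ and let $g=[rB]$. For $h\in H$, the difference
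\[
G_m(g,h)-G_m(0,h)=a^{-1/2}\bigl(\Phi(h+g)-\Phi(h)\bigr)-a^{-1/2}\bigl(\Phi(g)-\Phi(0)\bigr)
\]
is bounded in $L^2$, because both terms are distributed as $W^m(B)$. In view of \eqref{gaps},
\begin{equation}\label{same}
\PP\bigl(I_m([rB])\ne I_m(0)\bigr)\to0 .
\end{equation}
By Lemma~\ref{basic}(i), the pair $(W^m_B,I_m([rB]))$ has the same law as $(W^m,I_m(0))$. Passing to the limit gives (W1).

\medskip
(iv) \emph{Property \textup{(W2)}.} Put $N_1=\lim Q(re_1)/a$ and $N_2=\lim Q(r(e_1+e_2))/a$. Then $N_1+N_2=1$. For $x\in\{e_1,e_1+e_2\}$, the two numbers $Q(rx)-2^{-m}Q(2^mrx)$ are nonnegative. By \eqref{good} their sum is at most $a/m$. Fix $n$. Dividing $2^m$ by $n$ with remainder and using subadditivity, we find
\[
Q(2^mrx)\le\frac{2^m}nQ(nrx)+na .
\]
Therefore
\[
Q(rx)-\frac am-n2^{-m}a\le\frac{Q(nrx)}n\le Q(rx).
\]
Dividing by $a$ gives (W2) for these two steps. The other six follow by rotation.

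\medskip
(v) \emph{Property \textup{(W3)}.} Fix a set $A$ of four points. Let $S^m_1,\dots,S^m_4$ be the four numbers in (W3), formed with $W^m$. Put
\[
\eta_m=\max\bigl\{|G_m([rB],h)|:B\in\cA_A,\ h\in H\setminus H_1\bigr\}.
\]
By \eqref{gaps}, $\eta_m\to0$ in probability. On the event that $I_m([rB])=1$ for all eight sets $B\in\cA_A$, we have
\[
Z_{[rB]+h}\le e^{\sqrt a\,\eta_m}Z_{[rB]}\qquad\text{for all }B\in\cA_A,\ h\in H .
\]
Apply Theorem~\ref{switch} to the four points of $rA$, with $g=[rB]$ and $B\in\cA_A$. Its left-hand side corresponds to the pair $\{B,A+B\}$. Apart from the shifts by $h$, its right-hand side involves the other three complementary pairs in $\cA_A$. On the event just described we thus obtain, for each $i$,
\[
S^m_i\le\max_{j\ne i}S^m_j+2\eta_m+a^{-1/2}\log12 .
\]
Since $a\to\infty$, it follows from \eqref{same} that $I_m(0)(S^m_i-\max_{j\ne i}S^m_j)^+\to0$ in probability. In the limit, on $\{I=1\}$, none of the four numbers exceeds all the others. This is (W3).

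\medskip
(vi) \emph{Property \textup{(W4)}.} Fix $A_1,\dots,A_n$ and $s$, and take the $\gamma_i$ independent of the couplings. For nonempty $U\subset\{1,\dots,n\}$ put
\[
R^m_U(u)=W^m\Bigl(\sum_{i\in U}A_i\Bigr)+s\sum_{i\in U}(\gamma_i+u),
\]
and let
\[
f_m(u)=\EE\Bigl[\Bigl(1+\sum_U\exp\bigl(\sqrt a\,R^m_U(u)\bigr)\Bigr)^{-1}\Bigr].
\]
For fixed $\gamma$, the expectation over $J$ is a function $\Psi$ as in Proposition~\ref{prekopa}, evaluated at $t_U=s\sqrt a\sum_{i\in U}(\gamma_i+u)$. It is therefore log-concave in $(\gamma,u)$. Integrating against the Gaussian density and using Pr\'ekopa's theorem again, we see that $f_m$ is log-concave.

The limits in law of the $R^m_U(u)$ have no atoms, and $a\to\infty$. Hence $f_m(u)$ converges for each $u$ to the probability in (W4). Pointwise limits preserve log-concavity.

\medskip
Thus $(W,I)$ is a linear defect field, which contradicts Theorem~\ref{none}.
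\end{proof}

\subsection{Proofs of the main results}

\begin{proof}[Proof of Theorems~\ref{main} and~\ref{seam}]
Let $m$ be as in Proposition~\ref{gain}, and put $n=7m$. Define $c\in(0,1)$ by $2^{-nc}=1-1/m$. The proposition and the bound $a_{k+n}\le2^na_k$ give
\[
a_{k+n}\le\max\bigl\{2^{n(1-c)}a_k,\ 2^nm\bigr\}\qquad\text{for all }k\ge0 .
\]
By induction, $a_{jn}\le2^{jn(1-c)}\max\{12\beta^2,2^nm\}$ for all $j\ge0$. Using $a_{k+1}\le2a_k$ between multiples of $n$, we obtain
\[
a_k\le C'(1+\beta^2)2^{k(1-c)}
\]
with a universal constant $C'$. Now expand the absolute values of both coordinates of $x$ in base two. Lemma~\ref{basic} yields
\[
Q(x)\le2\sum_{k:\,2^k\le|x|}a_k\le C(1+\beta^2)|x|^{1-c}.
\]
This is Theorem~\ref{seam}. Theorem~\ref{main} is the case $x=Le_1$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor}]
As $\beta\to\infty$, the variable $-\beta^{-1}D(Le_1)$ converges to the difference of the ground state energies. So (i) follows from Theorem~\ref{seam} and Fatou's lemma. For $g=[\{0,x\}]$, Theorem~\ref{seam} bounds the number $s$ in Corollary~\ref{scale} by a universal multiple of $(1+\beta)|x|^{(1-c)/2}$. Parts (i) and (iii) of that corollary then give (ii) and (iii).
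\end{proof}

\section{Proof of the switching inequality}\label{proofswitch}

It remains to prove Theorem~\ref{switch}. The couplings are fixed in this section.

\begin{proof}[Proof of Theorem~\ref{switch}]
Suppose first that two of the four points have the same projection to the torus. The twist $h$ defined by this pair lies in $H$. For some $j$, the pair is $\{x_1,x_j\}$ or its complement in $A$. Then $g_j+h$ equals $0$ or $[A]$. In either case the term indexed by $(j,h)$ equals the left-hand side, and we are done.

Suppose now that the four projections are distinct. We denote them again by $x_1,\dots,x_4$. By \eqref{contour}, up to a factor common to all terms, $Z_{g'}Z_{g''}$ is the total weight of the pairs $(\omega,\omega')$ of edge sets in the classes $g'$ and $g''$. The weight of a pair is
\[
\prod_{e\in\omega}e^{-2\beta J_e}\prod_{e\in\omega'}e^{-2\beta J_e}.
\]

For a pair counted by $Z_gZ_{g+[A]}$, the vertices of odd degree in $\eta=\omega+\omega'$ are exactly $x_1,\dots,x_4$. The component of $x_1$ in $\eta$ contains an even number of them. For each such edge set $\eta$ we can therefore fix a self-avoiding path $\pi(\eta)\subset\eta$ from $x_1$ to some $x_j$ with $j\ne1$. Consider the map
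\[
(\omega,\omega')\longmapsto\bigl(\omega+\pi(\eta),\ \omega'+\pi(\eta)\bigr).
\]
It leaves $\eta$ unchanged, so it is injective. Each edge of $\pi(\eta)$ belongs to exactly one of $\omega$ and $\omega'$, and the map moves it to the other. Hence the weight is preserved.

Finally, $\pi(\eta)$ and $g_j$ have the same vertices of odd degree. So the class of $\pi(\eta)$ is $g_j+h$ for some $h\in H$, and the image pair is counted by $Z_{g+g_j+h}Z_{g+[A]+g_j+h}$. Summing over all pairs $(\omega,\omega')$ proves the inequality.
\end{proof}

\begin{thebibliography}{99}

\bibitem{ALW} M. Aizenman, M. La\'inz Valc\'azar and S. Warzel. Pfaffian correlation functions of planar dimer covers. arXiv:1609.02824.

\bibitem{ANSW} L.-P. Arguin, C. M. Newman, D. L. Stein and J. Wehr. Fluctuation bounds for interface free energies in spin glasses. \emph{J. Stat. Phys.} \textbf{156} (2014), 221--238.

\bibitem{AL} P. M. Aronow and P. Lopatto. Quantitative Parisi formulas and fluctuations in the Sherrington--Kirkpatrick model. arXiv:2609.09103.

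\bibitem{BMRU} I. Bieche, R. Maynard, R. Rammal and J. P. Uhry. On the ground states of the frustration model of a spin glass by a matching method of graph theory. \emph{J. Phys. A} \textbf{13} (1980), 2553--2576.

\bibitem{BoM} J. Boursier and J.-C. Mourrat. Free energy of non-convex multi-species Ising spin glasses with external fields. arXiv:2610.18350.

\bibitem{BM} A. J. Bray and M. A. Moore. Lower critical dimension of Ising spin glasses: a numerical study. \emph{J. Phys. C} \textbf{17} (1984), L463--L468.

\bibitem{CWZ} M. Chueng, H. Wang and K. Zhu. Boundary free energies, quenched mixing, and Gibbs-state selection in disordered Ising models. arXiv:2608.24261.

\bibitem{CGG} P. Contucci, C. Giardin\`a and C. Giberti. Interaction-flip identities in spin glasses. \emph{J. Stat. Phys.} \textbf{135} (2009), 1181--1203.

\bibitem{DW} A. Dress and W. Wenzel. A greedy-algorithm characterization of valuated $\Delta$-matroids. \emph{Appl. Math. Lett.} \textbf{4} (1991), 55--58.

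\bibitem{EA} S. F. Edwards and P. W. Anderson. Theory of spin glasses. \emph{J. Phys. F} \textbf{5} (1975), 965--974.

\bibitem{FH} D. S. Fisher and D. A. Huse. Equilibrium behavior of the spin-glass ordered phase. \emph{Phys. Rev. B} \textbf{38} (1988), 386--411.

\bibitem{HY} A. K. Hartmann and A. P. Young. Lower critical dimension of Ising spin glasses. \emph{Phys. Rev. B} \textbf{64} (2001), 180404.

\bibitem{KC} L. P. Kadanoff and H. Ceva. Determination of an operator algebra for the two-dimensional Ising model. \emph{Phys. Rev. B} \textbf{3} (1971), 3918--3939.

\bibitem{McM} W. L. McMillan. Scaling theory of Ising spin glasses. \emph{J. Phys. C} \textbf{17} (1984), 3179--3187.

\bibitem{McQ} C. McQuillan. Approximating Holant problems by winding. arXiv:1301.2880.

\bibitem{Pre} A. Pr\'ekopa. On logarithmic concave measures and functions. \emph{Acta Sci. Math. (Szeged)} \textbf{34} (1973), 335--343.

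\bibitem{Stein} D. L. Stein. Frustration and fluctuations in systems with quenched disorder. arXiv:1406.0816.

\end{thebibliography}

\end{document}
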